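\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\tP}{{}^t\!P}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\lr}[1]{\langle #1\rangle}

\title{On the Smooth Solvability of\\ Planar Elliptic Equations with Degeneracies}
\author{Claude}
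\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} A necessary and sufficient condition is found
for the local solvability in $C^\infty$ of a real second order
operator in the plane whose principal part is semidefinite and
nonzero. The degeneracy set and the lower order terms are arbitrary.
The only obstruction is a sequence of short arcs along which the
operator is tangential and has unbounded spectrum. In particular, a
sum of two squares of smooth vector fields, one of them nonzero, can
fail to be locally solvable in $C^\infty$. With a suitable potential it
has no smooth local solution other than $0$, although it has nontrivial
solutions of class $C^k$ for every $k$.

\begin{center}CONTENTS\end{center}
\begin{itemize}\setlength{\itemsep}{0pt}
\item[] Introduction
\item[1] Preliminaries and Main Results
\item[2] Basic Solutions along an Arc
\item[3] The Estimates
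\item[4] The Nonhomogeneous Equation: Existence
\item[5] The Nonhomogeneous Equation: Nonexistence
\item[6] The Homogeneous Equation $Pu=0$
\item[7] Equations Generated by a Complex Vector Field
\item[] References
\end{itemize}

\section*{Introduction}
We study operators
\begin{equation}\label{gen}
P=a_{11}\pa_x^2+2a_{12}\pa_x\pa_y+a_{22}\pa_y^2+a_1\pa_x+a_2\pa_y+a_0
\end{equation}
with real $C^\infty$ coefficients near a point $p$ of the plane, where
the matrix $(a_{ij})$ is nonnegative and is not zero. The energy method
(see \cite{KN}, \cite{OR}) solves $Pu=f$ in the class $C^k$ for any
given $k$, but in a neighborhood of $p$ that shrinks as $k$ grows. The
same shrinking occurs in Lin's theorem on isometric embedding
\cite{Lin}. We ask when there is a $C^\infty$ solution. For operators of
principal type, H\"ormander \cite{Hor} proved that the
Nirenberg--Treves Condition (P), which gives solutions of finite
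smoothness \cite{BF}, gives smooth solutions too. The characteristics
of $P$ are double, and a new condition is needed.

Our starting point is the work of Meziani \cite{Mez} on equations
generated by a complex vector field $L$ that is tangent to a closed
curve on which $L\wedge\ov L$ vanishes to first order. The solutions are
described there through basic solutions, which behave like powers
$r^\sig$ of the distance to the curve. That paper points out the lack of
a local theory for second order equations generated by degenerate
fields, beyond special cases such as \cite{GT}. We settle the question
of smooth local solvability for all operators (\ref{gen}). The answer is
governed by the same geometry, with arcs in place of the closed curve.

Consider a maximal curve $\gamma$ along which $P$ is tangential, in the
sense that $Pu|_\gamma$ depends only on $u|_\gamma$. If $\gamma$ is a
compact arc, a two-point boundary value problem attaches to it a set of
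exponents $\sig$. We call $\gamma$ resonant if there are arbitrarily
large positive exponents. This can be read off from the coefficients.
The main result (Theorem \ref{local}) is that \emph{$P$ is locally
solvable in $C^\infty$ at $p$ if and only if some neighborhood of $p$
contains no resonant arc.} For example, let $\phi\ge0$ be a smooth
function whose zero set is
$\{0\}\cup\bigcup_{n\ge1}[2^{-2n-1},2^{-2n}]$. Then
\begin{equation}\label{ex}
\pa_x^2+\big((y+\phi(x))\pa_y\big)^2
\end{equation}
is not locally solvable in $C^\infty$ at $0$. To our knowledge, no
operator (\ref{gen}) with this property was known. In Kannai's
unsolvable equation \cite{Kan} the principal part vanishes and changes
sign. We also find a sum of two squares with a potential for which every
smooth germ of a solution of $Pu=0$ at the origin is zero
(Theorem \ref{trivial}). This is a real second order counterpart of the
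vector fields with only constant solutions found by Nirenberg
\cite{Nir}; see also \cite{JT}.

The closest earlier work is due to Christ \cite{Ch1}, \cite{Ch2}. In his
study of the worm domains he showed that a sum of squares on a torus can
fail to be globally regular because of one such arc. We take from him
this geometry, and the idea of playing Sobolev estimates outside an
exceptional set of exponents against the exceptional exponents
themselves. His result concerns one distinguished solution. Here all
local solutions have to be excluded, and the converse has to be proved
for an arbitrary degeneracy set and drift. For first order equations
near a closed degeneracy curve, see \cite{BM}.

The results are stated in section 1 and the exponents are studied in
section 2. Section 3 contains the main estimate. Sufficiency is proved
in section 4 and necessity in section 5. Section 6 treats the
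homogeneous equation. In section 7 we return to equations generated by
a complex vector field, and show that Condition (P) rules out the
obstruction, both for the second order equation and for the equation
$Lu=Au+B\ov u+f$.

\section{Preliminaries and Main Results}
We put $P$ in a normal form, define the resonant arcs, and state the
criterion. An operator is said to be \emph{smoothly solvable at $p$} if,
for every $f$ that is $C^\infty$ near $p$, the equation with right side
$f$ has a $C^\infty$ solution in some neighborhood of $p$.

After a linear change of variables and a division, we may assume that
$a_{11}=1$ in (\ref{gen}). Take as new variable $y$ a first integral of
$\pa_x+a_{12}\pa_y$. This removes the mixed derivative. Conjugation by a
positive function then removes the term in $\pa_x$. These operations do
not affect smooth solvability. So we consider, in a bounded open
rectangle $\Om=J\times J'$,
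\begin{equation}\label{nf}
P=\pa_x^2+\pa_y(a\,\pa_y)+b\,\pa_y+c,\qquad a\ge0,\quad c\le |J|^{-2},
\end{equation}
with $a,b,c\in C^\infty(\Om,\R)$. The bound on $c$ holds when $J$ is
short, and for any $J$ when $c\le 0$. Let
\[
\rho=a+b^2 .
\]
An \emph{arc} of $P$ is a set $\gamma=I\times\{y_0\}$, where $I$ is a
connected component of $\{x\in J:\rho(x,y_0)=0\}$ that is not a point.
The arcs are the maximal curves along which $P$ is tangential. On
$\gamma$ we have $a=a_y=b=0$, and we put
\[
\alpha(x)=\tfrac12a_{yy}(x,y_0)\ge0,\qquad \beta(x)=b_y(x,y_0).
\]
The arc is \emph{trapped} if it is compact. It is \emph{resonant} if it
is trapped and one of $\alpha$, $\beta$ is positive at some point of
$I$.

\begin{theo}\label{local}
The operator $P$ is smoothly solvable at $p\in\Om$ if and only if some
neighborhood of $p$ contains no resonant arc.
\end{theo}

There is also a semiglobal statement.

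\begin{theo}\label{semi}
\begin{enumerate}
\item[$1.$] Suppose that $P$ has no resonant arc, and let $R\subset\Om$
be a closed rectangle. There is a finite dimensional space
$\FF\subset C^\infty(\Om)$ such that, for every $f\in C^\infty(\Om)$,
the equation $Pu=f+g$ has a $C^\infty$ solution in the interior of $R$
for some $g\in\FF$.
\item[$2.$] Let $\gamma$ be a resonant arc, and let
$\FF\subset C^\infty(\Om)$ be finite dimensional. The set of $f$ such
that $Pu=f+g$ has a $C^\infty$ solution near $\gamma$ for some $g\in\FF$
is meager in $C^\infty(\Om)$.
\end{enumerate}
\end{theo}

\begin{rem}
If $a$ and $b$ are real analytic in $x$, no arc is trapped, and $P$ is
smoothly solvable everywhere. For the operator (\ref{ex}), the segments
$[2^{-2n-1},2^{-2n}]\times\{0\}$ are resonant arcs, with $\alpha=1$. They
are also resonant for $\pa_x^2+(y+\phi(x))\pa_y$, with $\beta=1$. On the
other hand, $\pa_x^2-(y+\phi(x))\pa_y$ has the same arcs and is smoothly
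solvable.
\end{rem}

\begin{rem}
The infinitesimal deformations of a convex graph $z=F(x,y)$ are governed
by the operator $F_{yy}\pa_x^2-2F_{xy}\pa_x\pa_y+F_{xx}\pa_y^2$. If
$F_{yy}>0$, then in the coordinates $x$ and $q=F_y$ it equals
$F_{yy}(\pa_x^2+\pa_qK\pa_q)$, where $K=\det D^2F$. So Theorem
\ref{local} decides its smooth solvability. For
$F=\frac12(1+x^2)y^2+\Phi(x)$ with $\Phi''=\phi$, we get
$K=(1+x^2)\phi+(1-3x^2)y^2$, and solvability fails at $0$.
\end{rem}

\section{Basic Solutions along an Arc}
We attach spectral values to each trapped arc and describe them in terms
of $\alpha$ and $\beta$. Let $\gamma=I\times\{0\}$ be an arc. For
$x\in I$ and $y>0$,
\[
P\big(y^\sig\psi(x)\big)=y^\sig\big(N(\sig)\psi+O(y)\big),
\]
where
\begin{equation}\label{ind}
N(\sig)=\frac{d^2}{dx^2}+\alpha(x)\,\sig(\sig+1)+\beta(x)\,\sig+c(x,0).
\end{equation}
Suppose that $\gamma$ is trapped. We call $\sig\in\C$ a \emph{spectral
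value} if $N(\sig)\psi=0$ has a solution $\psi\not\equiv0$ that vanishes
at both ends of $I$. The functions $y^\sig\psi(x)$ play the role of the
basic solutions of \cite{Mez}. A real number $r$ is \emph{regular} for
$P$ if no trapped arc has a spectral value with real part $r-\frac12$.

The transpose $\tP$ has the form (\ref{nf}), with $b$ and $c$ replaced by
$-b$ and $c-b_y$. The bound on its last coefficient still holds at the
points where $b_y=0$. It has the same arcs as $P$, and its operator
(\ref{ind}) is $N(-1-\sig)$. Hence $-r$ is regular for $\tP$ if and only
if $r$ is regular for $P$.

\begin{lem}\label{spec}
\begin{enumerate}
\item[$1.$] A resonant arc has arbitrarily large real spectral values.
\item[$2.$] If $P$ has no resonant arc, every $r\ge\frac12$ is regular.
\item[$3.$] In all cases, every $r$ outside a countable set is regular.
\end{enumerate}
\end{lem}

\begin{proof}
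For real $\sig$, let $\lambda_1(\sig)<\lambda_2(\sig)<\cdots$ be the
Dirichlet eigenvalues of $-N(\sig)$. They are continuous in $\sig$. On a
resonant arc, the potential in (\ref{ind}) tends to $+\infty$ with
$\sig$, uniformly on a subinterval. By the min-max principle each
$\lambda_j(\sig)$ tends to $-\infty$. Given $\sig_0$, choose $j$ with
$\lambda_j(\sig_0)>0$. Then $\lambda_j$ vanishes at some $\sig>\sig_0$.

On a trapped arc that is not resonant, $\alpha\equiv0$ and $\beta\le0$.
If $\mathrm{Re}\,\sig\ge0$, a Dirichlet solution satisfies
$\int|\psi'|^2\le|J|^{-2}\int|\psi|^2$. It is zero by Poincar\'e's
inequality $\int|\psi'|^2\ge\pi^2|J|^{-2}\int|\psi|^2$. This proves part
2.

For the same reason $0$ is never a spectral value, and a trapped arc
with $\alpha\equiv\beta\equiv0$ has none. The spectral values of a
trapped arc are thus the zeros of an entire function that is not
identically zero. Finally, only countably many arcs have
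$(\alpha,\beta)\not\equiv0$. Indeed, each contains a point with rational
abscissa at which $a_y=0\ne a_{yy}$ or $b=0\ne b_y$, and a vertical line
contains only countably many such points.
\end{proof}

\section{The Estimates}
In this section $Q$ denotes either $P$ or $\tP$, and $a,b,c$ denote its
coefficients. We show that $Q$ satisfies a Sobolev estimate at every
regular exponent.

Fix a closed rectangle $R=J_0\times J_0'\subset\Om$ and a compact
interval $J_1\subset J$ that contains $J_0$ in its interior. We extend
$P$ to $J\times\R$ as follows. Multiply $a,b,c$ by a function
$\theta(y)\in C_0^\infty(J')$ with $0\le\theta\le1$ and $\theta=1$ near
$J_0'$. Then add to $a$ a smooth function $a_*(y)\ge0$ that vanishes
exactly on $J_0'$ and equals $1$ for large $|y|$. This creates no new
arc, and does not change the action of $Q$ on distributions supported in
$R$. Since $a\ge0$, we have $|a_y|\le C\sqrt a$ on $J_1\times\R$.

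Let $\lr{\eta}=(1+\eta^2)^{1/2}$. Fourier multipliers $m(D)$ act in the
variable $y$, and $\La=\lr D$. We put $\HH^s=L^2(\R_x;H^s(\R_y))$ and
$\|u\|_s=\|\La^su\|$, where $\|\cdot\|$ is the $L^2$ norm. The union and
the intersection of these spaces are $\HH^{-\infty}$ and $\HH^{\infty}$.
Let $\DD$ be the set of $w\in H^2(\R^2)$ that vanish for $x\notin J_0$.
Define
\[
\|w\|_E^2=\|w\|^2+\|w_x\|^2+\|\sqrt a\,w_y\|^2,\qquad
\EE(w)=\|w\|_E+\|\rho w\|_{1/2},
\]
and let $\|g\|_*$ be the supremum of $|\lr{g,\varphi}|$ over the test
functions $\varphi$ in the interior of $J_1\times\R$ with
$\|\varphi\|_E\le1$. Note that
\begin{equation}\label{rho}
\|\sqrt\rho\,w\|^2\le\EE(w)\,\|w\|_{-1/2}.
\end{equation}

\subsection{Conjugation and the energy inequality}
Up to an operator of order $-1$, $\La^rQ\La^{-r}$ is the differential
operator
\[
Q_rw=Qw+r\,\pa_y(a_yw)+\Big(\frac{r(r-1)}2\,a_{yy}+rb_y\Big)w .
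\]
We need this fact for more general weights.

\begin{lem}\label{weight}
Let $m(\eta)>0$ satisfy $|m^{(j)}|\le C_j\lr\eta^{-j}m$ for all $j$, and
put $\mu_1=\eta m'/m$, $\mu_2=\eta^2m''/m$. If $w=m(D)u\in\DD$, then
\[
\|m(D)Qu-Q_rw\|_*\le C\|(\mu_1-r)(D)w\|+C\|(\mu_2-r^2+r)(D)w\|
+C'\|w\|_{-1}.
\]
Here $C$ depends only on $Q$, and $C'$ only on $Q$ and the $C_j$. For
$m=\lr\eta^r$, the right side is $O(\|w\|_{-1})$.
\end{lem}

\begin{proof}
For a coefficient $\varphi$, the operator
\begin{equation}\label{taylor}
m(D)\,\varphi-\sum_{j<k}\frac{(-i)^j}{j!}(\pa_y^j\varphi)\,m^{(j)}(D)
\end{equation}
is $m(D)$ followed by an operator of order $-k$, with bounds that depend
only on $\varphi$ and the $C_j$. Using $k=3$ for $a$, $k=2$ for $b$ and
$k=1$ for $c$, we get
\[
m(D)Qu=Qw+\pa_y\big(a_y\mu_1(D)w\big)+\tfrac12a_{yy}\mu_2(D)w
+b_y\mu_1(D)w
\]
up to a term of $L^2$ norm $O(\|w\|_{-1})$. It remains to subtract
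$Q_rw$ and use $|a_y|\le C\sqrt a$.
\end{proof}

\begin{lem}\label{energy}
For every $r\in\R$ there is $C$ such that
$\EE(w)\le C(\|Q_rw\|_*+\|w\|)$ for all $w\in\DD$.
\end{lem}

\begin{proof}
Integration by parts gives
\begin{equation}\label{id}
\|w_x\|^2+\|\sqrt a\,w_y\|^2=-\mathrm{Re}\lr{Q_rw,w}
+\iint\Big(c+(r-\tfrac12)b_y+\tfrac{r^2}2a_{yy}\Big)|w|^2 .
\end{equation}
This bounds $\|w\|_E$, and $\|aw\|_1\le C\|w\|_E$. It remains to bound
$\|bw\|_{1/2}$. Let $T=\La^{-1}\pa_y$. The derivative of its symbol is
$i\lr\eta^{-3}$, so $T^*aT-a$ has order $-2$. Hence
$\|bTw\|_E\le C\|w\|_E$. Pairing $Q_rw$ with $bTw$, we find
\[
|\lr{bw_y,bTw}|\le C\big(\|Q_rw\|_*\|w\|_E+\|w\|_E^2\big).
\]
The operators $T^*b^2\pa_y$ and $b\La b$ differ by an operator of order
$0$. So $\lr{bw_y,bTw}=\|bw\|_{1/2}^2+O(\|w\|^2)$.
\end{proof}

\subsection{The estimate near a line}
The next lemma is the only place in this section where the spectral
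values enter.

\begin{lem}\label{line}
Let $r$ be regular for $Q$ and let $y_0\in J_0'$. There are $\delta>0$
and $C$ such that $\|w\|\le C\|Q_rw\|_*$ for every $w\in\DD$ that
vanishes for $|y-y_0|>\delta$.
\end{lem}

\begin{proof}
Take $y_0=0$. If the lemma is false, there are $w_n\in\DD$, supported in
$|y|\le\delta_n\to0$, with $\|w_n\|=1$ and $\|Q_rw_n\|_*\to0$. The
condition on the supports gives $\|w_n\|_{-1/2}\to0$. By Lemma
\ref{energy} and (\ref{rho}), $\|w_n\|_E$ is bounded and
$\|\sqrt\rho\,w_n\|\to0$. The functions
$x\mapsto\|w_n(x,\cdot)\|_{L^2(\R)}$ are bounded in $H^1(J_1)$. After
passing to a subsequence, they converge uniformly to a continuous
function $h$ with
\[
\int h^2dx=1,\qquad \rho(x,0)h(x)\equiv0 .
\]
We claim that $a_{yy}(x,0)=b_y(x,0)=0$ on the open set $O=\{h>0\}$.
Granting this, (\ref{id}) gives
\[
\limsup\|\pa_xw_n\|^2\le\int c(x,0)h^2dx\le|J|^{-2},
\]
which contradicts Poincar\'e's inequality.

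To prove the claim, let $I=[x_-,x_+]$ be a component of
$\{x\in J_1:\rho(x,0)=0\}$ that meets $O$. Each end of $I$ is an end of
$J_1$ or a limit of points where $\rho(x,0)>0$. So $h(x_\pm)=0$. On
$I\times\R$ we have $a=y^2\tilde a$ and $b=y\tilde b$, with $\tilde a$,
$\tilde b$ smooth and bounded, $\tilde a(x,0)=\alpha$ and
$\tilde b(x,0)=\beta$.

Let $\cA$ be the self-adjoint operator in $L^2(\R_y)$ given by
$y\pa_y=i\cA-\frac12$. The Mellin transform on the two half-lines turns
$\cA$ into multiplication by a real variable $t$. For $\ell\ge1$, let
$\Pi_\ell$ be the spectral projection onto $|t|\le\ell$. Since
$C_0^\infty(\R)$ is a core for $\cA$ and $a\le Cy^2$, any
$\varphi\in H^1_0(I;L^2)$ with $\cA\varphi\in L^2$ can serve as a test
function, and
\begin{equation}\label{test}
\|\varphi\|_E\le C(\|\varphi_x\|+\|\cA\varphi\|).
\end{equation}

\emph{Step 1: for each $\ell$, $\Pi_\ell w_n\to0$ in $L^2(I\times\R)$.}
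Moving the coefficients to the right of $y\pa_y$, we can write on
$I\times\R$
\[
Q_rw=w_{xx}+\sum_{j=0}^2\cA^j(q_jw),
\]
with smooth functions $q_j(x,y)$. If $q_j(x,y)$ is replaced by
$q_j(x,0)$, this operator becomes $N(r-\frac12+i\cA)$, where $N$ is the
operator (\ref{ind}) of $Q$. Now $(q_j(x,y)-q_j(x,0))w_n\to0$ in $L^2$,
and $\Pi_\ell\cA^j$ is bounded. Testing with functions
$\varphi=\Pi_\ell\varphi$ and using (\ref{test}), we get
\[
N(r-\tfrac12+i\cA)\,\Pi_\ell w_n\longrightarrow0\quad\mbox{in }
H^{-1}(I;L^2).
\]
Suppose first that both ends of $I$ are interior to $J_1$. Then
$I\times\{0\}$ is a trapped arc and $r-\frac12+it$ is never a spectral
value. Hence, uniformly for $|t|\le\ell$ and $V\in H^1(I)$,
\begin{equation}\label{ode}
\|V\|^2_{L^2(I)}\le C_\ell\Big(\|N(r-\tfrac12+it)V\|^2_{H^{-1}(I)}
+|V(x_-)|^2+|V(x_+)|^2\Big).
\end{equation}
In the other case, all the $w_n$ vanish on a fixed subinterval of $I$,
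which lies between $J_0$ and an end of $J_1$. For functions $V$ that
vanish there, (\ref{ode}) follows from uniqueness in the Cauchy problem.
In both cases we apply (\ref{ode}) to the Mellin transform of $w_n$ and
integrate over $|t|\le\ell$. Since $h(x_\pm)=0$, Step 1 follows.

\emph{Step 2: $\alpha=0$ on $O\cap I$.} Let $I'\subset I$ be a compact
interval on which $\alpha>0$. On $I'\times[-\delta_n,\delta_n]$ we have
$y^2\le Ca$, so $\cA w_n$ is bounded in $L^2(I'\times\R)$. The norm of
$(1-\Pi_\ell)w_n$ in this space is thus at most $C/\ell$. By Step 1,
$\int_{I'}h^2\le C/\ell^2$ for every $\ell$. So $h=0$ on $I'$.

\emph{Step 3: $\beta=0$ on $O\cap I$.} Otherwise there is an open
interval $I'\subset O\cap I$ on which $\beta\ne0$. By Step 2,
$a\le C|y|^3$ and $|a_y|\le Cy^2$ on $I'\times\R$. Choose
$\zeta\in C_0^\infty(I')$ with $\zeta\ge0$ and $\zeta\not\equiv0$, and put
\[
\varphi_n=\zeta(x)\,\cA^{-1}(1-\Pi_\ell)w_n .
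\]
With $C$ independent of $n$ and $\ell$, we have
$\|\varphi_n\|+\|\pa_x\varphi_n\|\le C/\ell$ and
$\|y\pa_y\varphi_n\|\le C$. Hence $\lr{Q_rw_n,\varphi_n}\to0$. In this
pairing, $\pa_x^2w_n$ and the terms of order zero contribute
$O(1/\ell)$. The terms that contain $a\pa_yw_n$ and $a_yw_n$ contribute
\[
-\big\langle y^{-1}(a\,\pa_yw_n+ra_yw_n),\,y\pa_y\varphi_n\big\rangle
=O(\delta_n^{1/2}).
\]
Finally, $b\,\pa_yw=i\cA(\tilde bw)-(\frac12\tilde b+y\tilde b_y)w$, and
so
\[
\lr{b\,\pa_yw_n,\varphi_n}=i\lr{\tilde bw_n,\zeta(1-\Pi_\ell)w_n}
+O(1/\ell).
\]
Let $n\to\infty$ and use Step 1. We get
$|\int\beta\zeta h^2dx|\le C/\ell$ for every $\ell$, which is
impossible. This proves the claim.
\end{proof}

\subsection{Sobolev estimates}
We patch the estimates near the lines together and deduce a regularity
statement.

\begin{prop}\label{main}
If $r$ is regular for $Q$, there is $C$ such that
\[
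\EE(w)\le C\big(\|Q_rw\|_*+\|w\|_{-1/2}\big)\qquad\forall w\in\DD .
\]
\end{prop}

\begin{proof}
Cover $J_0'$ by finitely many of the intervals given by Lemma
\ref{line}. Take subordinate cutoff functions $\chi_j(y)$ with
$\sum\chi_j=1$ near $J_0'$. We have
\[
[Q_r,\chi_j]w=2\pa_y(a\chi_j'w)+\big(b\chi_j'+ra_y\chi_j'-(a\chi_j')_y\big)w,
\]
so $\|[Q_r,\chi_j]w\|_*\le C\|\sqrt\rho\,w\|$. On the support of
$1-\sum\chi_j$, the function $\rho\ge a_*$ has a positive lower bound.
Therefore
\[
\|w\|\le C\big(\|Q_rw\|_*+\|\sqrt\rho\,w\|\big).
\]
Insert this in Lemma \ref{energy} and absorb the last term by means of
(\ref{rho}).
\end{proof}

\begin{prop}\label{reg}
Let $r$ be regular for $Q$ and let $\kappa>0$ be small enough. If
$u\in\HH^{r-\kappa}$ is supported in $R$ and $Qu\in\HH^{r+\kappa}$, then
$u\in\HH^{r+\kappa}$.
\end{prop}

\begin{proof}
Let $\kappa\le\frac14$. For $0<\ep,\ep'<1$, put
\begin{equation}\label{m}
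m_\ep(\eta)=\lr\eta^{r+\kappa}\lr{\ep\eta}^{-2\kappa},\qquad
m(\eta)=m_\ep(\eta)\lr{\ep'\eta}^{-2}.
\end{equation}
These weights satisfy the hypothesis of Lemma \ref{weight} uniformly. We
have $w_\ep=m_\ep(D)u\in L^2$, and the equation shows that
$w=m(D)u\in\DD$. Apply Proposition \ref{main} and Lemma \ref{weight} to
$w$, and let $\ep'\to0$. The functions $\mu_j$ converge boundedly to
those of $m_\ep$, which satisfy
\[
|\mu_1-r|+|\mu_2-r^2+r|\le C(\kappa+\lr\eta^{-2}).
\]
By dominated convergence,
\[
\|w_\ep\|\le C\big(\|Qu\|_{r+\kappa}+\kappa\|w_\ep\|+\|u\|_{r-\kappa}\big),
\]
with $C$ independent of $\kappa$ and $\ep$. If $C\kappa<1$, then
$\|w_\ep\|$ stays bounded as $\ep\to0$.
\end{proof}

\section{The Nonhomogeneous Equation: Existence}
We prove part 1 of Theorem \ref{semi} and the sufficiency in Theorem
\ref{local}. The duality argument is of the type used in \cite{Hor}. We
rely on the following criterion (\cite{MV}, 26.1): a continuous linear
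map of Fr\'echet spaces is onto if the inverse image of every bounded
set under its transpose is bounded. Let $\HH^s_R$ be the set of elements
of $\HH^s$ that are supported in $R$.

\begin{lem}\label{dual}
Suppose that, for every $s\ge1$,
\begin{equation}\label{hyp}
v\in\HH^{-\infty}_R,\quad \tP v\in\HH^{-s}\quad\Longrightarrow\quad
v\in\HH^{-s-1}.
\end{equation}
Then the conclusion of part $1$ of Theorem $\ref{semi}$ holds for $R$,
and $P$ is smoothly solvable at every interior point of $R$.
\end{lem}

\begin{proof}
By the closed graph theorem, the functions $v$ in (\ref{hyp}) satisfy
$\|v\|_{-s-1}\le C(\|\tP v\|_{-s}+\|v\|_{-s-2})$. The equation then
bounds $\|v_{xx}\|_{-s-3}$, so the last term is compact. Hence the space
$\mathcal N(R)=\{v\in\HH_R^{-\infty}:\tP v=0\}$ has finite dimension
$d$. Choose $g_1,\dots,g_d\in C_0^\infty(\Om)$ that separate its
elements. The usual compactness argument gives
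\begin{equation}\label{apr}
\|v\|_{-s-1}\le C_s\Big(\|\tP v\|_{-s}+\sum_j|\lr{v,g_j}|\Big).
\end{equation}

Let $F$ be the Fr\'echet space of restrictions of $\HH^\infty$ to the
interior of $R$. Its dual is $\HH_R^{-\infty}$. Let
$F_1=\{u\in F:Pu\in F\}$, with the graph topology, and consider the map
\[
F_1\oplus\C^d\longrightarrow F,\qquad (u,t)\longmapsto Pu+\sum t_jg_j .
\]
Let $v$ range over the inverse image of a bounded set under the
transpose. The numbers $\lr{v,g_j}$ are bounded. By equicontinuity and
the Hahn--Banach theorem, there is an $s\ge1$ such that
\[
\lr{v,Pu}=\lr{v_0,u}+\lr{v_1,Pu}\qquad\forall u\in F_1,
\]
with $v_0$, $v_1$ in a bounded subset of $\HH_R^{-s}$. Thus
$\tP(v-v_1)=v_0$. By (\ref{apr}), $v$ stays bounded in $\HH^{-s-1}$. So
the map is onto. If $u\in F$ and $Pu$ is smooth, the equation shows that
$u$ is smooth. This proves the first assertion.

Now let the rectangle shrink to an interior point $p$. Hypothesis
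(\ref{hyp}) is preserved. The finite dimensional spaces $\mathcal N(R)$
decrease, so they are eventually constant. Their elements are then
supported at $p$. Being $L^2$ functions of $x$, they vanish. Hence $d=0$
for a small rectangle.
\end{proof}

Suppose that $P$ has no resonant arc. By Lemma \ref{spec}, every
$r\le-1$ is regular for $\tP$. Let $v$ be as in (\ref{hyp}) and let $r$
be the supremum of the $t$ with $v\in\HH^t$. If $r<-s$, then Proposition
\ref{reg} gives $v\in\HH^{r+\kappa}$, which is absurd. So (\ref{hyp})
holds, and part 1 of Theorem \ref{semi} follows. The sufficiency in
Theorem \ref{local} follows by taking for $\Om$ a small rectangle about
$p$. $\quad\Box$

\medskip
For comparison we record the classical fact that finite smoothness is
never obstructed.

\begin{prop}\label{finite}
For every $k$, each $p\in\Om$ has a neighborhood in which $Pu=f$ has a
$C^k$ solution for every $f\in C_0^\infty(\Om)$, with
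$|u(p)|\le C\|f\|_{H^{k+2}}$.
\end{prop}

\begin{proof}
Let $s=k+2$, and let $v\in C_0^\infty(R)$ be supported within a distance
$\delta$ of $p$. Then $w=\La^{-s}v$ satisfies $\|w\|\le\delta\|w_x\|$.
For small $\delta$, Lemmas \ref{weight} and \ref{energy} give
$\|v\|_{-s}\le C\|\tP v\|_{-s}$. The Hahn--Banach theorem gives a
solution with $\|u\|_s\le C\|f\|_s$. By the equation, its $H^s$ norm
near $p$ is at most $C\|f\|_{H^s}$.
\end{proof}

\section{The Nonhomogeneous Equation: Nonexistence}
Let $\gamma=I\times\{0\}$ be a resonant arc, with $I=[x_-,x_+]$. We show
that Sobolev estimates on the two sides of a spectral value impose a
compatibility condition on $Pu$.

Since $I$ is a component of the zero set of $\rho(\cdot,0)$, the arc has
a countable basis of neighborhoods made of closed rectangles $R$ with
$\rho>0$ on their vertical sides. Fix such an $R$. Call $\chi$
\emph{admissible} if it is a test function in the interior of $R$, equal
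to $1$ near $\gamma$, and such that $\rho>0$ on the support of $\chi_x$.
For each admissible $\chi$ there is another one that equals $1$ near the
support of $\chi$. Fix $\chi_0\in C_0^\infty(\Om)$ equal to $1$ near $R$,
and put
\[
\|f\|_{(s)}=\|\chi_0f\|_s,\qquad
M_s(u)=\|u\|_s+\|u_x\|_s+\|\rho u\|_{s+1/2}.
\]

\subsection{Two lemmas}
The potential $V$ in the first lemma will be used in section 6.

\begin{lem}\label{int}
Let $s>0$ be regular for $P$ and let $\chi$ be admissible. There are $C$
and $\ep_0>0$ with the following property. If $f,V\in C^\infty(\Om)$,
$\sup_R|V|\le\ep_0$, and $u\in C^\infty(R)$ solves $(P+V)u=f$, then
\[
M_s(\chi u)\le C\Big(\|f\|_{(s)}+\big(1+\|V\|_{(s)}\big)\|u\|_{C^1(R)}\Big).
\]
\end{lem}

\begin{proof}
Let $\tilde\chi$ be admissible and equal to $1$ near the support of
$\chi$, and put $\tilde u=\tilde\chi u$. Proposition \ref{main} and Lemma
\ref{weight}, applied to $\La^s(\chi u)$, give
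\[
M_s(\chi u)\le C\big(\|\chi f\|_s+\|V\chi u\|_s
+\|\La^s[P,\chi]\tilde u\|_*+\|\tilde u\|_{s-1/2}\big).
\]
By the standard product estimate in $H^s(\R_y)$,
\[
\|V\chi u\|_s\le C\big(\ep_0\|\chi u\|_s+\|V\|_{(s)}\sup_R|u|\big),
\]
and the first term can be absorbed if $\ep_0$ is small. Next,
\[
[P,\chi]\tilde u=2\pa_x(\chi_x\tilde u)+2\pa_y(a\chi_y\tilde u)
+\big(b\chi_y-(a\chi_y)_y-\chi_{xx}\big)\tilde u .
\]
The functions $\chi_x$, $\chi_{xx}$, $b\chi_y$ and $(a\chi_y)_y$ are
$O(\sqrt\rho)$. So (\ref{taylor}) gives
\[
\|\La^s[P,\chi]\tilde u\|_*\le
C\big(\|\sqrt\rho\,\La^s\tilde u\|+\|\tilde u\|_{s-1}\big).
\]
Moreover,
\[
\|\sqrt\rho\,\La^s\tilde u\|^2\le
\|\rho\tilde u\|_{s+1/4}\|\tilde u\|_{s-1/4}+C\|\tilde u\|^2_{s-1/2}
\le CM_{s-1/4}(\tilde u)^2 .
\]
Altogether,
\[
M_s(\chi u)\le C\big(\|f\|_{(s)}+\|V\|_{(s)}\sup_R|u|+M_{s'}(\tilde\chi u)\big)
\]
for any $s'\ge s-\frac14$. By Lemma \ref{spec} we can take $s'$ regular
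and smaller than $s-\frac18$, and repeat the argument. After finitely
many steps $s'\le0$, and then the last term is at most
$C\|u\|_{C^1(R)}$.
\end{proof}

Let $\sig$ be a real spectral value of $\gamma$. Let $\psi$ be a
corresponding real solution of $N(\sig)\psi=0$, extended by zero outside
$I$. Let
\[
0<s_1<\sig+\tfrac12<s_2 .
\]
Choose a real even function $\vartheta\in C_0^\infty(-2,2)$ that equals
$1$ on $[-1,1]$. For $0<\ep\le\frac12$ and $0<\tau<1$, define Schwartz
functions $G_\ep$ and $g_{\ep,\tau}$ by
\[
\widehat{G_\ep}(\eta)=|\eta|^\sig\big(\vartheta(\ep\eta)-\vartheta(\eta/\ep)\big),
\qquad g_{\ep,\tau}(y)=\tau^{-s_1-1/2}G_\ep(y/\tau).
\]
The Fourier transform of $G_\ep$ vanishes near $0$. So, for $s\ge0$ and
$j\ge0$,
\begin{equation}\label{g}
\|g_{\ep,\tau}\|_{H^{-s}}\le C_\ep\tau^{s-s_1},\qquad
\|y(y\pa_y)^jg_{\ep,\tau}\|_{H^{-s_1}}\le C_\ep\tau .
\end{equation}

\begin{lem}\label{obs}
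Let $v_\tau\in C_0^\infty(R)$ satisfy $M_{s_1}(v_\tau)\le C$ and
$\|v_\tau\|_{s_2}\le C\tau^{s_1-s_2}$. Then
\[
\lim_{\ep\to0}\ \limsup_{\tau\to0}\
\big|\lr{Pv_\tau,\psi\,g_{\ep,\tau}}\big|=0 .
\]
\end{lem}

\begin{proof}
Write $g=g_{\ep,\tau}$ and $k_\tau(x)=\int v_\tau(x,y)g(y)dy$. Then
\[
\lr{Pv_\tau,\psi g}=\iint_{I\times\R}v_\tau\,\tP(\psi g)\,dxdy
-\big[\psi'k_\tau\big]_{x_-}^{x_+}.
\]
Fix $\ep$. By (\ref{g}), $k_\tau$ is bounded in $H^1(J_1)$. Writing
$\rho(x,0)=\rho(x,y)+y\rho_1(x,y)$, we also get
\[
\|\rho(\cdot,0)k_\tau\|_{L^2}\le\|\rho v_\tau\|_{s_1+1/2}\|g\|_{H^{-s_1-1/2}}
+C\|v_\tau\|_{s_1}\|yg\|_{H^{-s_1}}\le C_\ep\tau^{1/2}.
\]
So every uniform limit of the $k_\tau$ vanishes where $\rho(x,0)>0$, and
hence at $x_\pm$. The boundary terms therefore tend to $0$.

On $I\times\R$, the operator $\tP$ differs from $N(-1-y\pa_y)$ by a sum
of terms $y(y\pa_y)^j$, $j\le2$, with smooth coefficients. By (\ref{g})
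these contribute at most $C_\ep\tau$. The Fourier transform turns
$-1-y\pa_y$ into $\eta\pa_\eta$, and
\[
N(\eta\pa_\eta)\big(\psi|\eta|^\sig\big)=|\eta|^\sig N(\sig)\psi=0 .
\]
So the only remaining terms are those in which $\eta\pa_\eta$ falls on
one of the two cutoff functions in $\widehat{G_\ep}$. Their Fourier
transforms are bounded by $C\tau^{1/2-s_1}|\tau\eta|^\sig$, with $C$
independent of $\ep$ and $\tau$. They are supported in
$\ep\le|\tau\eta|\le2\ep$ or in $1/\ep\le|\tau\eta|\le2/\ep$. The terms
of the first kind have $\HH^{-s_1}$ norm at most $C\ep^{\sig+1/2-s_1}$.
Those of the second kind have $\HH^{-s_2}$ norm at most
$C\tau^{s_2-s_1}\ep^{s_2-\sig-1/2}$. Hence
\[
\limsup_{\tau\to0}|\lr{Pv_\tau,\psi g}|\le
C\big(\ep^{\sig+1/2-s_1}+\ep^{s_2-\sig-1/2}\big),
\]
and both exponents are positive.
\end{proof}

\subsection{End of the proofs of Theorems \ref{local} and \ref{semi}}
\label{end}
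Let $\FF$ be finite dimensional, with a norm $|\cdot|$, and let $n\ge1$.
Let $S$ be the set of $f\in C^\infty(\Om)$ such that $Pu=f+g$ in $R$ for
some $u\in C^\infty(R)$ and $g\in\FF$ with $\|u\|_{C^1(R)}+|g|\le n$.
The set in part 2 of Theorem \ref{semi} is a countable union of such
sets. So it is enough to show that $S$ is nowhere dense.

Suppose that it is not. Since $S$ is convex and symmetric, there is a
$k$ such that the closure of $S$ contains every function of small enough
$C^k(\Om)$ norm. By Lemma \ref{spec} we can choose a real spectral value
$\sig$ of $\gamma$ and regular numbers $s_1$, $s_2$ with
\begin{equation}\label{choice}
k+\tfrac12<s_1<\sig+\tfrac12<s_2 .
\end{equation}
Choose a real function $\psi_0\in C_0^\infty(I)$ with $\psi\psi_0\ge0$
and $\int\psi\psi_0=1$. Choose a real even Schwartz function $H\ne0$
whose Fourier transform is nonnegative and supported in
$1\le|\eta|\le2$. The number $\kappa_0=\int HG_\ep$ is positive and does
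not depend on $\ep$. Put
\begin{equation}\label{f}
f_\tau(x,y)=\tau^{s_1-1/2}\psi_0(x)H(y/\tau).
\end{equation}
Then
\[
\|f_\tau\|_{C^k}\to0,\qquad \|f_\tau\|_{(s_i)}\le C\tau^{s_1-s_i},\qquad
\lr{f_\tau,\psi\,g_{\ep,\tau}}=\kappa_0 .
\]
Along a sequence $\tau\to0$, we can thus find $u_\tau\in C^\infty(R)$,
bounded in $C^1(R)$, with
\[
Pu_\tau=f_\tau+e_\tau\quad\mbox{in }R,
\]
where $e_\tau$ is bounded in $C^\infty(\Om)$. Let $\chi$ be admissible.
By Lemma \ref{int} with $V=0$, the functions $v_\tau=\chi u_\tau$
satisfy the hypotheses of Lemma \ref{obs}. On the other hand,
\[
Pv_\tau=f_\tau+\chi e_\tau+\big((\chi-1)f_\tau+[P,\chi]u_\tau\big).
\]
Fix $\ep$. The pairing of $\chi e_\tau$ with $\psi g_{\ep,\tau}$ tends
to $0$, by (\ref{g}) with $s=s_1+1$. The last term is uniformly bounded
and vanishes near $\gamma$, so its pairing is $O(\tau^j)$ for every $j$.
Hence $\lr{Pv_\tau,\psi g_{\ep,\tau}}\to\kappa_0$ for every $\ep$. This
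contradicts Lemma \ref{obs} and completes the proof of Theorem
\ref{semi}.

Finally, suppose that every neighborhood of $p$ contains a resonant arc.
Choose resonant arcs $\gamma_j$ that shrink to $p$. A smooth solution
near $p$ is a smooth solution near some $\gamma_j$. By part 2 of Theorem
\ref{semi}, the right sides for which there is one form a meager set.
This completes the proof of Theorem \ref{local}. $\quad\Box$

\section{The Homogeneous Equation $Pu=0$}
For a generic potential, a resonant arc forces every smooth solution to
have a zero. Together with the maximum principle, this gives the
following theorem.

\begin{theo}\label{trivial}
There are real $C^\infty$ functions $\omega$ and $c$ near $0\in\R^2$,
with $c<0$, such that the equation
\begin{equation}\label{hom}
\pa_x^2u+(\omega\,\pa_y)^2u+cu=0
\end{equation}
has the following properties.
\begin{enumerate}
\item[$1.$] Every $C^\infty$ solution near $0$ vanishes identically near
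$0$.
\item[$2.$] For every $k$, there is a $C^k$ solution near $0$ with
$u(0)\ne0$.
\end{enumerate}
\end{theo}

Let $\Om=(-1,1)^2$ and $P_0=\pa_x^2+(\omega\pa_y)^2$, where
$\omega\in C^\infty(\ov\Om,\R)$. This operator has the form (\ref{nf}),
with $a=\omega^2$ and $b=-\omega\omega_y$. Let $\mathcal V$ be the set
of negative functions in $C^\infty(\ov\Om,\R)$. It is open, and hence is
a Baire space.

\begin{lem}\label{zero}
Let $\gamma$ be a resonant arc of $P_0$. For all $c$ outside a meager
subset of $\mathcal V$, every real $C^\infty$ solution of
$(P_0+c)u=0$ near $\gamma$ has a zero on $\gamma$.
\end{lem}

\begin{proof}
After a translation, $\gamma=I\times\{0\}$. Fix $R$ as in section 5 and
$n\ge1$. Let $S$ be the set of $c\in\mathcal V$ for which there is a
real solution $u\in C^\infty(R)$ with $\|u\|_{C^1(R)}\le n$ and
$u\ge1/n$ on $\gamma$. It is enough to show that $S$ is nowhere dense.

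Otherwise, for some $k$, the closure of $S$ contains a $C^k$ ball about
a function $c_0\in\mathcal V$. Let $P=P_0+c_0$. For this operator choose
$\sig$, $s_1$, $s_2$ and $f_\tau$ as in (\ref{choice}) and (\ref{f}).
Along a sequence $\tau\to0$, there are $e_\tau\to0$ in $C^\infty$ and
solutions $u_\tau$ of
\[
(P+V_\tau)u_\tau=0,\qquad V_\tau=f_\tau+e_\tau,
\]
with $\|u_\tau\|_{C^1(R)}\le n$ and $u_\tau\ge1/n$ on $\gamma$. We have
$\sup|V_\tau|\to0$ and $\|V_\tau\|_{(s_i)}\le C\tau^{s_1-s_i}$. So Lemma
\ref{int} shows again that $v_\tau=\chi u_\tau$ satisfies the hypotheses
of Lemma \ref{obs}. Now
\[
Pv_\tau=-f_\tau v_\tau-e_\tau v_\tau+[P,\chi]u_\tau .
\]
Fix $\ep$ and pair with $\psi g_{\ep,\tau}$. The last term is negligible,
as before. The middle term is negligible because
$\|e_\tau v_\tau\|_{s_1}\to0$. Since $v_\tau$ is uniformly Lipschitz,
\begin{align*}
\lr{f_\tau v_\tau,\psi g_{\ep,\tau}}
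&=\iint\psi(x)\psi_0(x)\,v_\tau(x,\tau Y)\,H(Y)G_\ep(Y)\,dxdY\\
&=\kappa_0\int\psi(x)\psi_0(x)\,u_\tau(x,0)\,dx+O(\tau)\ \ge\
\frac{\kappa_0}{n}+O(\tau).
\end{align*}
This contradicts Lemma \ref{obs}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{trivial}$]
Let $\Gamma_j$ be the circle with center $0$ and radius $2^{-j}$,
$j\ge1$. Choose disjoint closed discs $D_n\subset\Om$, with radii
tending to $0$, that miss the origin and these circles and accumulate at
every point of every $\Gamma_j$. In $D_n$ take a horizontal segment
$I_n\times\{y_n\}$ and a test function $\omega_n$ that equals
$y-y_n+\phi_n(x)$ near this segment. Here $\phi_n$ is a smooth function
that vanishes exactly on $I_n$. Put $\omega=\sum\ep_n\omega_n$, where the
$\ep_n>0$ are so small that the series converges in $C^\infty$. Each
segment $I_n\times\{y_n\}$ is a resonant arc of $P_0$. Choose
$c\in\mathcal V$ such that the conclusion of Lemma \ref{zero} holds for
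all of them.

Let $u$ be a smooth solution near $0$. We may assume that it is real.
For large $j$, every point of $\Gamma_j$ is a limit of zeros of $u$, so
$u=0$ on $\Gamma_j$. Since $c<0$, $u$ can have neither a positive
maximum nor a negative minimum inside $\Gamma_j$. This proves part 1.

The line $x=0$ is noncharacteristic. So, by Borel's lemma, there is a
smooth $u_0$ with $u_0(0)=1$ such that $(P_0+c)u_0$ is flat at $0$.
Cutting off this flat function gives a test function $f$ that agrees
with it near $0$ and has arbitrarily small $H^{k+2}$ norm. Proposition
\ref{finite} gives a $C^k$ solution of $(P_0+c)u_1=f$ with
$|u_1(0)|<1$. The function $u_0-u_1$ proves part 2.
\end{proof}

\section{Equations Generated by a Complex Vector Field}
We apply the results to the two types of equations considered in
\cite{Mez}, for an arbitrary smooth nonvanishing complex vector field
$L$. After a change of coordinates and a division, we have locally
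\[
L=\pa_x+i\omega(x,y)\,\pa_y
\]
with $\omega$ real. Condition (P) means that none of the functions
$\omega(\cdot,y)$ changes sign.

\subsection{The second order equation}
Let $q$ be a complex and $c$ a real smooth function, and let
\begin{equation}\label{LL}
P=\tfrac12(L\ov L+\ov LL)+qL+\ov q\,\ov L+c .
\end{equation}
Up to a positive factor, this class of operators is unchanged when $L$
is multiplied by a nonvanishing function.

\begin{cor}
The operator $(\ref{LL})$ fails to be smoothly solvable at $p$ if and
only if every neighborhood of $p$ contains a compact arc that is maximal
among the curves to which $L$ is tangent, and at some point of which
$L\wedge\ov L$ vanishes to exactly first order. This does not depend on
$q$ and $c$, and never happens if $L$ satisfies Condition $(P)$.
\end{cor}

\begin{proof}
In the normal form (\ref{nf}), $a=\omega^2$ and $b$ is a smooth multiple
of $\omega$. So the arcs are the maximal horizontal segments on which
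$\omega=0$. On such a segment $\alpha=\omega_y^2$, and $\beta$ is a
multiple of $\omega_y$. A trapped arc is thus resonant exactly when
$\omega_y\not\equiv0$ on it, and Theorem \ref{local} applies.

If $I\times\{y_0\}$ is trapped, then $\omega(x_1,y_0)\ne0$ for some
$x_1$. Under Condition (P), $\omega$ then has one sign for all $y$ near
$y_0$. Hence $\omega_y=0$ on the arc.
\end{proof}

\subsection{The first order equation}
Let $\cl u=Lu-Au-B\ov u$, with $A$ and $B$ smooth. This operator is only
$\R$-linear, so it is not covered by the theorem of \cite{Hor}. The
method of sections 3 and 4 applies, and is simpler here. We use the
following known consequence of Condition (P) (see \cite{BF} and
\cite{BCH}, Chapter IV): for every $\ep_0>0$, each point has a
neighborhood $U$ such that
\begin{equation}\label{L2}
\|w\|\le\ep_0\|Lw\|\qquad\forall w\in C_0^\infty(U).
\end{equation}

\begin{theo}
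If $L$ satisfies Condition $(P)$, then $\cl$ is smoothly solvable at
every point.
\end{theo}

\begin{proof}
For the pairing $\mathrm{Re}\iint uv$, the transpose of $\cl$ is $-\cp$,
where
\[
\cp v=Lv+(A+i\omega_y)v+\ov B\,\ov v .
\]
Cut off the coefficients for large $|y|$, and let
$M=1+\sup(|A|+|B|+|\omega_y|)$. Take $\ep_0=1/(4M)$ in (\ref{L2}), and
let $R\subset U$ be a closed rectangle about the given point $p=0$. We
show that Proposition \ref{reg} holds for $\cp$, for every real $r$.

Let $v\in\HH_R^{r-\kappa}$ with $\cp v\in\HH^{r+\kappa}$. Let $m$ be
given by (\ref{m}) and put $w=m(D)v$. Since $m$ is real and even,
(\ref{taylor}) gives
\begin{equation}\label{first}
\|(L+ir\omega_y)w\|\le\|\cp v\|_{r+\kappa}+M\|w\|+M\|(\mu_1-r)(D)w\|
+C\|w\|_{-1}.
\end{equation}
The function $\Theta=\int_0^x\omega_y\,dx$ is real, and
\[
L(e^{ir\Theta}w)=e^{ir\Theta}\big(Lw+ir\omega_yw-r\Theta_y\,\omega w\big).
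\]
Apply (\ref{L2}) to $\chi(y)e^{ir\Theta}w$, where $\chi=1$ near $J_0'$.
Since $v$ is supported in $R$, the errors due to $\chi$ are
$O(\|w\|_{-1})$, by (\ref{taylor}). We get
\begin{equation}\label{second}
\|w\|\le\ep_0\|(L+ir\omega_y)w\|+C\big(\|\omega w\|+\|w\|_{-1}\big).
\end{equation}
For $\varphi=\omega w$, integration by parts gives
\[
\|\varphi_x\|^2+\|\omega\varphi_y\|^2\le\|L\varphi\|^2
+C\big(\|\varphi_x\|+\|\omega\varphi_y\|\big)\|w\| .
\]
Hence $\|\omega^2w\|_1\le C(\|Lw\|+\|w\|)$, and so
\[
\|\omega w\|^2\le C\big(\|Lw\|+\|w\|\big)\|w\|_{-1}.
\]
Combining this with (\ref{first}) and (\ref{second}), we obtain
\[
\|w\|\le C\big(\|\cp v\|_{r+\kappa}+\|(\mu_1-r)(D)w\|+\|w\|_{-1}\big).
\]
Letting $\ep'\to0$ and then $\ep\to0$, as in Proposition \ref{reg}, gives
$v\in\HH^{r+\kappa}$ for small $\kappa$.

Therefore (\ref{hyp}) holds for ${}^t\cl$. The proof of Lemma \ref{dual}
applies to $\cl$ over the real numbers, with $v_x$ in place of $v_{xx}$,
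and gives the theorem.
\end{proof}

\end{document}
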